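\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{setup}[thm]{Setup}

\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Lace}{\mathrm{Lace}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
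\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\iso}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\title{Localizing motives are not compactly generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the category of localizing motives is not compactly generated over any nonzero connective commutative ring spectrum, including the sphere, the integers and every field. The proof rests on a pro-constancy theorem for K-theory with coefficients in a compact motive, and gives an explicit nonzero motive receiving no nonzero map from a compact one. We deduce that smooth categorical compactifications and categorical resolutions can fail to exist in every characteristic.
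\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $R$ be a commutative ring spectrum. Among the localizing invariants of $R$-linear stable categories which preserve filtered colimits, there is a universal one \cite{BGT1,HSS}
\[
  \UU\colon \Cat_R \longrightarrow \Mot_R .
\]
Its target is the category of localizing motives. The unit of $\Mot_R$ is compact and corepresents algebraic K-theory, and the motives of smooth and proper categories are compact as well. However, $\Mot_R$ is constructed by imposing relations among non-compact objects, so it is not clear that it has enough compact objects.

Efimov \cite{EfRig} proved that $\Mot_R$ is rigid, and in particular a retract of a compactly generated category. He also showed that it is not compactly generated for $R=\mathbb{Q}[x]$. To our knowledge, the following question has remained open for the sphere, for the integers and for every field.

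\begin{question}\label{q-compact}
Is $\Mot_R$ compactly generated?
\end{question}

For motives of varieties, generation by smooth and proper objects comes from resolution of singularities. Resolution has two noncommutative counterparts. The first was proposed by To\"en, and the second asks for categorical resolutions in the sense of Kuznetsov--Lunts \cite{KL}.

\begin{question}\label{q-res}
Let $k$ be a field. Is every finitely presented $k$-linear category a quotient of a smooth and proper one? Does every proper $k$-linear category embed in a smooth and proper one?
\end{question}

In characteristic zero, Efimov \cite{EfComp} answered both parts negatively. His obstruction is Kaledin's degeneration theorem \cite{Kal}, whose conclusion can fail in positive characteristic.

\subsection{Main results}

Our first result answers Question~\ref{q-compact} for all connective bases.

\begin{theorem}[Theorem~\ref{main}]\label{A}
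For every nonzero connective $\mathbb{E}_\infty$-ring $R$, the category $\Mot_R$ is not compactly generated.
\end{theorem}

The same holds over every nonempty quasi-compact quasi-separated scheme, see Corollary~\ref{general-base}.

The witness is explicit. Write $T(V)$ for the free $\mathbb{E}_1$-$R$-algebra on a module $V$. The simplicial sphere $\Delta^2/\partial\Delta^2$ presents $T(\Sigma^4R)$ as the geometric realization of a simplicial algebra $T_\bullet$ whose terms are free on generators of degree $2$. Set
\[
  Z:=\cofib\big(|\UU(T_\bullet)|\longrightarrow \UU(T(\Sigma^4R))\big)\quad\in\quad\Mot_R .
\]
We show that $Z\neq0$, while $\hom(M,Z)=0$ for every compact motive $M$.

Theorem~\ref{A} also settles Question~\ref{q-res} in the remaining characteristics.

\begin{theorem}[Theorem~\ref{no-res}]\label{B}
Over every field there is a finitely presented category which is not a quotient of a smooth and proper category. There is also a proper category which does not embed fully faithfully in a smooth and proper category.
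\end{theorem}

Both results come from a continuity property of $\KK^M(A):=\hom(\one,M\otimes\UU(A))$, the K-theory of an algebra $A$ with coefficients in a motive $M$.

\begin{theorem}[Propositions~\ref{pro-const} and~\ref{linear}]\label{C}
Let $R$ be connective and let $M\in\Mot_R$ be compact. There is an integer $c_0$ such that, for all $c\geq c_0$, the functor $\KK^M$ sends $c$-connective maps of connective $\mathbb{E}_1$-$R$-algebras to $(c-c_0)$-connective maps of spectra.
\end{theorem}

\begin{example}
Let $\mathbb{S}[x]\to R$ be an $\mathbb{E}_2$-map with $x$ of positive even degree, and let $(R/x^n)$ be the quotient tower studied by Ben-Moshe \cite{BM}. For compact $M$, Theorem~\ref{C} shows that each tower $(\pi_i\KK^M(R/x^n))_n$ is eventually constant, and that
\[
  \KK^M(R)\iso\lim_n\KK^M(R/x^n).
\]
Some hypothesis on $M$ is needed, since the right hand side vanishes for $M=\UU(R[x^{-1}])$.
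\end{example}

\subsection{Outline of the proof}

Our argument resembles the method by which \cite{BM} compares the K-theory of a ring spectrum with that of its quotient tower. There, a continuity theorem computes the K-theory of a large categorical limit. The Verdier quotient of this limit by a smaller category is then shown to be invisible to the invariant at hand. The argument is organized around one pro-constancy statement, which holds because its error terms have ever higher weight. In our setting, connectivity plays the role of weight.

\paragraph{Two products.}
For compact $M$, the functor $\KK^M$ preserves products of stable categories (Proposition~\ref{products}). Given connective algebras $A_n$, the product of the $\Perf(A_n)$ contains the subcategory of uniformly bounded sequences. Two Eilenberg swindles show that the Verdier quotient has zero motive (Proposition~\ref{bounded}).

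\paragraph{Pro-constancy and Theorem~\ref{C}.}
Suppose that the connectivity of $A_n\to B_n$ tends to infinity. Uniformly bounded sequences of modules over $A_n$ and over $B_n$ then have the same germs at $n=\infty$. Hence each homotopy group of $\KK^M$ ignores sufficiently connective ideals (Proposition~\ref{pro-const}). The excision theorem of Land--Tamme \cite{LT} upgrades this to a linear bound.

\paragraph{Geometric realizations.}
Relative $\KK^M$-theory maps to its linearization, which is a form of topological Hochschild homology and preserves geometric realizations. The error terms are again relative $\KK^M$-theories, for ideals which are at least twice as connective. Together with the linear bound, this forces relative $\KK^M$-theory to preserve geometric realizations (Theorem~\ref{realization}). In particular, compact motives do not see $Z$.

\paragraph{Periodicity and Theorem~\ref{A}.}
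We detect $Z$ using the coefficients $k[\beta^{\pm1}]$, where $k$ is a field and $|\beta|=2$. With these coefficients, generators of degree $2$ and of degree $4$ are indistinguishable. The reduced K-theory of the target in the definition of $Z$ then begins in degree $3$, while that of the source is $5$-connective.

\subsection{Relation to other work and further directions}

\paragraph{Refined invariants.}
Efimov's argument over $\mathbb{Q}[x]$ computes a refinement of negative cyclic homology for an open subscheme of the base. Meyer--Wagner \cite{MW} carry out related arithmetic computations. A field has no such open subschemes, and our obstruction is of a different kind. We do rely on Efimov's rigidity theorem and on its proof, recalled in Theorem~\ref{efimov}.

\paragraph{Continuity.}
Our method resembles that of \cite{BM}, which builds on \cite{EfLim}, but uses none of its theorems. The study of K-theory of products goes back to Carlsson \cite{Car}, and we use the version of Kasprowski--Winges \cite{KW}. Comparisons of bounded and unbounded products also appear in work on nuclear modules \cite{CF,EfLim}.

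\paragraph{Trace methods.}
For $M=\one$, Theorem~\ref{C} is due to Waldhausen \cite{Wal1}, and Theorem~\ref{realization} is classical. The standard proofs use the plus construction, which is not available with general coefficients. Our reduction to the linearization is modeled on the proof of the Dundas--Goodwillie--McCarthy theorem \cite{McC,Ras}. Levy--Sosnilo \cite{LS} extend trace methods beyond connective rings under a different hypothesis, namely the existence of a $c$-structure.

\paragraph{Gluing.}
Turning a bimodule into a counterexample to Question~\ref{q-res} by gluing along it is an idea from \cite{EfComp}. Unlike the examples given there, ours are not explicit.

\paragraph{Other bases.}
Our argument does not cover periodic bases such as $\mathrm{KU}$ or $k[\beta^{\pm1}]$. It also does not address compact generation of $\mathbb{A}^1$-invariant motives.

\subsection{Notation and conventions}

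\begin{enumerate}
\item Categories are $\infty$-categories, $\hom$ denotes the mapping spectrum, and $\KK$ denotes nonconnective K-theory.
\item $\Cat_R$ consists of the small idempotent complete $R$-linear stable categories. Stable subcategories and Verdier quotients are implicitly idempotent completed.
\item Algebras are $\mathbb{E}_1$-$R$-algebras, and unadorned tensor products are over $R$. We abbreviate $F(\Perf(A))$ to $F(A)$.
\item A map is $c$-connective if its fiber is $c$-connective.
\item For a functor $F$ and a map of algebras $f\colon A\to B$, we write $F[f]:=\fib(F(A)\to F(B))$.
\item For a $B$-bimodule $J$, the trivial square-zero extension is $B\oplus J$, and we set $\widetilde F(B;J):=F[B\oplus J\to B]$.
\end{enumerate}

\section{Products and pro-constancy}

\begin{setup}
We fix a connective $\mathbb{E}_\infty$-ring $R$.
\end{setup}

\subsection{Trace-class functors and products}

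We recall the basic properties of motives from \cite{BGT1,BGT2,HSS,EfRig}. The category $\Mot_R$ is stable and presentably symmetric monoidal, and $\UU$ is symmetric monoidal. The motives of algebras generate $\Mot_R$ under colimits and desuspensions. Writing $\KK(M):=\hom(\one,M)$, we have $\KK(\UU(\CC))\simeq\KK(\CC)$.

\begin{defn}
Let $X^\vee$ denote the internal hom from $X$ to the unit of a closed symmetric monoidal category. A map $X\to Y$ is \emph{trace-class} if it is induced by a map $\one\to X^\vee\otimes Y$. An object is \emph{basic nuclear} if it is the colimit of a sequence of trace-class maps.
\end{defn}

Symmetric monoidal functors preserve trace-class maps. In $\Cat_R$, the category $\CC^\vee$ consists of the $R$-linear functors $\CC\to\Perf(R)$, and a trace-class functor $\CC\to\DD$ is one induced by an object of $\CC^\vee\otimes\DD$.

\begin{thm}[Efimov {\cite{EfRig}}]\label{efimov}
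\leavevmode
\begin{enumerate}
\item $\Mot_R$ is rigid. In particular, its unit is compact, and its compact objects are exactly its dualizable objects.
\item $\Mot_R$ is generated under colimits and desuspensions by the motives of the basic nuclear objects of $\Cat_R$.
\end{enumerate}
\end{thm}

By the first part, $\KK^M(\CC):=\KK(M\otimes\UU(\CC))$ preserves colimits in $M$. For fixed $M$, it is a localizing invariant which preserves filtered colimits. The next statement is a consequence of Efimov's results, and we include the deduction.

\begin{prop}\label{products}
If $M$ is compact, then $\KK^M\colon\Cat_R\to\mathrm{Sp}$ preserves products.
\end{prop}

\begin{proof}
We first work in either $\Cat_R$ or $\Mot_R$. On both, $\KK$ preserves sequential colimits and products. For products in $\Cat_R$, this is the theorem of \cite{KW}.

Let $X=\colim X_m$ be a colimit along trace-class maps. For every object $C$, the transition map factors naturally through an internal hom
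\[
  X_m\otimes C\longrightarrow\underline{\hom}(X_m^\vee,C)\longrightarrow X_{m+1}\otimes C .
\]
The middle term preserves products in $C$. Passing to the colimit of the interleaved sequences, we find that the canonical map
\begin{equation}\label{eq-nuclear}
  \KK\Big(X\otimes\prod_nC_n\Big)\longrightarrow\colim_m\prod_n\KK(X_m\otimes C_n)
\end{equation}
is an isomorphism.

Now let $X\in\Cat_R$ be basic nuclear. Apply \eqref{eq-nuclear} to $X$ and categories $\CC_n$, and also to $\UU(X)$ and the motives $\UU(\CC_n)$. The two targets agree, so
\[
  \KK\Big(M\otimes\UU\big(\prod_n\CC_n\big)\Big)\longrightarrow\KK\Big(M\otimes\prod_n\UU(\CC_n)\Big)
\]
is an isomorphism for $M=\UU(X)$. By Theorem~\ref{efimov}(2), it is an isomorphism for all $M$. If $M$ is compact, then it is dualizable, so the target is $\prod_n\KK^M(\CC_n)$.
\end{proof}

\subsection{Comparison of the bounded and full products}

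Let $A$ be a connective algebra. We say that an $A$-module $X$ has \emph{weight $\leq m$} if every map from $X$ to an $(m+1)$-connective module is null. This condition is stable under sums, extensions and retracts, and every perfect module satisfies it for some $m$. Attaching finitely many cells in each degree shows that an almost perfect module $X$ fits into a cofiber sequence
\begin{equation}\label{eq-weight}
  X_{\leq m}\longrightarrow X\longrightarrow X_{>m},
\end{equation}
where $X_{\leq m}$ is perfect of weight $\leq m$, and $X_{>m}$ is $(m+1)$-connective. If $X$ has weight $\leq b$, then $X_{>m}$ has weight $\leq\max(b,m+1)$.

\begin{defn}
Let $(A_n)$ be a sequence of connective algebras, and put $\PP:=\prod_n\Perf(A_n)$. The \emph{bounded product} $\PP^b\subset\PP$ consists of the sequences $(X_n)$ for which there is an $a$ such that every $X_n$ is $(-a)$-connective and of weight $\leq a$.
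\end{defn}

\begin{prop}\label{bounded}
The inclusion induces an isomorphism $\UU(\PP^b)\iso\UU(\PP)$.
\end{prop}

\begin{proof}
Let $\PP^-\subset\PP$ consist of the sequences whose weights have a common upper bound. It suffices to show that $\PP/\PP^-$ and $\PP^-/\PP^b$ have zero motive.

We use Verdier's criterion. Let $\CC$ and $\mathcal{N}$ be stable subcategories of $\DD$. Then $\CC/(\CC\cap\mathcal{N})\to\DD/\mathcal{N}$ is fully faithful if every map from an object of $\mathcal{N}$ to an object of $\CC$ factors through $\CC\cap\mathcal{N}$. The same conclusion holds if every map from an object of $\CC$ to an object of $\mathcal{N}$ factors in this way.

\emph{The first quotient.} Let $\CC_n^-$ consist of the $\omega_1$-compact $A_n$-modules $X$ which admit, for each $m$, a map to a perfect module with fiber of weight $\leq m$. By \eqref{eq-weight}, this perfect module may be chosen $(m+1)$-connective. Any map in $\CC_n^-$ then extends to a map between such approximations, so $\CC_n^-$ is closed under cofibers. Thus it is an $R$-linear stable subcategory containing $\Perf(A_n)$.

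Put $\cQ:=\prod_n\CC_n^-$, and let $\cQ^-\subset\cQ$ consist of the sequences whose weights have a common upper bound. Taking $m=0$ in the definition shows that $\PP/\PP^-\to\cQ/\cQ^-$ is essentially surjective. It is fully faithful because a map from a module of weight $\leq a$ to a perfect module $Y$ factors through $Y_{\leq a}$.

Consider the functor $S(X):=\bigoplus_{i\geq0}\Sigma^{-2i}X$. Every $X\in\CC_n^-$ has bounded above weight, so for given $m$ all but finitely many summands of $S(X)$ have weight $\leq m$. Hence $S$ preserves $\CC_n^-$. It also preserves upper bounds on weights, so it acts on $\cQ$ and on $\cQ^-$. On either category, the isomorphism $S\simeq\mathrm{id}\oplus\Sigma^{-2}S$ gives $\UU(S)=\mathrm{id}+\UU(S)$. Therefore $\UU(\cQ)=\UU(\cQ^-)=0$.

\emph{The second quotient.} Let $\cQ'$ be the product of the categories of almost perfect $A_n$-modules, and let $\cQ^+\subset\cQ'$ consist of the uniformly bounded below sequences. By \eqref{eq-weight} with $m=0$, the functor $\PP^-/\PP^b\to\cQ'/\cQ^+$ is essentially surjective. It is fully faithful because a map from $X\in\PP^-$ to a sequence of $(m+1)$-connective modules factors through $X_{>m}\in\PP^b$. Finally, the functor $\bigoplus_{i\geq0}\Sigma^{2i}$ acts on $\cQ'$ and on $\cQ^+$, so both have zero motive.
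\end{proof}

\subsection{Pro-constancy for compact motives}

Combining the last two propositions gives the statement on which the rest of the paper depends.

\begin{prop}\label{pro-const}
Let $M$ be compact and let $i\in\mathbb{Z}$. There is an integer $c\geq1$ such that $\pi_i\KK^M[f]=0$ for every $c$-connective map $f$ of connective algebras.
\end{prop}

\begin{proof}
Otherwise, for each $n\geq1$ there is an $n$-connective map $f_n\colon A_n\to B_n$ with $\pi_i\KK^M[f_n]\neq0$. Define the category of germs
\[
  \GG(A):=\colim_m\ \PP^b\big((A_n)_{n\geq m}\big),
\]
where the transition functors are the projections. Define $\GG(B)$ in the same way. We claim that extension of scalars $\GG(A)\to\GG(B)$ is an equivalence.

Let $X_n$ have weight $\leq a$ and let $Y_n$ be $(-a)$-connective. The map
\[
  \hom_{A_n}(X_n,Y_n)\longrightarrow\hom_{B_n}(B_n\otimes_{A_n}X_n,\,B_n\otimes_{A_n}Y_n)
\]
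has fiber $\hom_{A_n}(X_n,\fib(f_n)\otimes_{A_n}Y_n)$, which is $(n-2a)$-connective. The functor $\colim_m\prod_{n\geq m}$ therefore sends these fibers to zero, which proves full faithfulness.

A perfect module which is $a$-connective and of weight $\leq a$ is a retract of a finite sum of copies of $\Sigma^aB_n$. By \eqref{eq-weight} and induction on the amplitude, the bounded product of the $\Perf(B_n)$ is thus generated, as a thick subcategory, by sequences of finite free modules. These lie in the essential image, which proves the claim.

By Propositions~\ref{products} and~\ref{bounded}, the fiber of $\KK^M(\GG(A))\to\KK^M(\GG(B))$ is $\colim_m\prod_{n\geq m}\KK^M[f_n]$. Its vanishing says that
\[
  \prod_n\pi_i\KK^M[f_n]\ \Big/\ \bigoplus_n\pi_i\KK^M[f_n]=0,
\]
which contradicts the choice of the $f_n$.
\end{proof}

\section{Linearization and geometric realizations}

\begin{setup}
In this section $M$ is a motive and $F:=\KK^M$.
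\end{setup}

\subsection{Square-zero approximations}

We need two ways of simplifying a map of algebras. In both, the error is quadratic in the ideal.

\begin{lem}\label{excision}
Consider a pullback square of connective algebras
\[
\begin{array}{ccc}
A&\xrightarrow{\ f\ }&B\\
\downarrow&&\downarrow\\
A'&\xrightarrow{\ f'\ }&B'
\end{array}
\]
in which both maps out of $A$ are $c$-connective, with $c\geq0$. There is a $(2c+2)$-connective map of connective algebras $g\colon C\to B'$ and a cofiber sequence
\[
  F[f]\longrightarrow F[f']\longrightarrow F[g].
\]
Both are natural in the square, and the formation of $g$ commutes with geometric realizations.
\end{lem}

\begin{proof}
We use the main theorem of \cite{LT} in its $R$-linear form. It provides a natural algebra $C$ through which the maps from $A'$ and $B$ to $B'$ factor. Its underlying module is $A'\otimes_AB$, and every localizing invariant sends the square with $C$ in place of $B'$ to a pullback. Hence $F[f]\simeq F[A'\to C]$, which gives the cofiber sequence.

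As a module, $B'$ is the pushout $A'\sqcup_AB$. The canonical map $A'\sqcup_AB\to A'\otimes_AB$ is a section of $g$, and its cofiber is $(A'/A)\otimes_A(B/A)$. So the fiber of $g$ is $(2c+2)$-connective. The last assertion can be checked on underlying modules, where it holds because relative tensor products preserve geometric realizations.
\end{proof}

\begin{lem}\label{first-order}
Let $f\colon A\to B$ be a $c$-connective map of connective algebras, with $c\geq1$. There is a $c$-connective $B$-bimodule $J$ and a factorization of $f$ through a square-zero extension
\[
  A\xrightarrow{\ f_0\ }A_1:=B\times_{B\oplus\Sigma J}B\longrightarrow B,
\]
such that $f_0$ is $2c$-connective. This is natural in $f$ and commutes with geometric realizations. If $f$ has a section, then $A_1\simeq B\oplus J$ over $B$.
\end{lem}

\begin{proof}
Let $I:=\fib(f)$, and let $\Sigma J$ be the relative $\mathbb{E}_1$-cotangent complex of $f$. By \cite[Theorem~7.3.5.1]{HA}, it is
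\[
  \Sigma J\simeq\fib(B\otimes_AB\to B)\simeq\Sigma I\otimes_AB .
\]
Define $A_1$ using the zero derivation and the universal derivation $b\mapsto b\otimes1-1\otimes b$, as in \cite[\S7.4.1]{HA}. The latter is trivialized on $A$, which gives $f_0$. On fibers over $B$, the map $f_0$ is the canonical map $I\to I\otimes_AB$. Hence $\fib(f_0)\simeq I\otimes_AI$, which is $2c$-connective. These formulas commute with geometric realizations.

A section of $f$ gives a section of $A_1\to B$, that is, a homotopy between the two derivations. This identifies $A_1$ with $B\oplus J$.
\end{proof}

\begin{const}\label{sequence}
Let $f$ be as in Lemma~\ref{first-order}. Put
\[
  F_0(f):=F[f],\qquad F_1(f):=F[A_1\to B],\qquad F_{j+1}(f):=\Omega^j\widetilde F(B;\Sigma^jJ)\quad(j\geq1).
\]
Note that $F[B\to B\oplus\Sigma^jJ]\simeq\Omega\widetilde F(B;\Sigma^jJ)$. Thus $f_0$, the pullback square defining $A_1$, and the pullback squares
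\[
  B\oplus\Sigma^{j-1}J\simeq B\times_{B\oplus\Sigma^jJ}B\qquad(j\geq2)
\]
give a sequence $F_0(f)\to F_1(f)\to F_2(f)\to\cdots$. We denote its colimit by $F_\infty(f)$.

By the two lemmas, for each $j\geq0$ there is a $(2c+2j)$-connective map of connective algebras $f_j$ with
\begin{equation}\label{eq-layers}
  \fib\big(F_j(f)\to F_{j+1}(f)\big)\simeq\Omega^jF[f_j].
\end{equation}
All of this is natural in $f$, and $f\mapsto f_j$ commutes with geometric realizations.
\end{const}

To describe $F_\infty$ we need the Dundas--McCarthy theorem \cite{DM} without connectivity hypotheses. For an $\mathbb{E}_1$-ring $S$ and an $S$-bimodule $N$, let $\Lace(S;N)$ be the category of perfect $S$-modules $X$ equipped with a map $X\to N\otimes_SX$. Harpaz--Nikolaus--Saunier \cite{HNS} prove that, naturally in $(S,N)$,
\begin{equation}\label{eq-DM}
  \colim_j\Omega^j\widetilde{\KK}\big(\Lace(S;\Sigma^jN)\big)\simeq\THH(S;N).
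\end{equation}
Here $\widetilde\KK$ is the fiber of the map to $\KK(S)$. Connective and nonconnective K-theory give the same colimit, since they agree in positive degrees.

\begin{lem}\label{linearization}
The functor $f\mapsto F_\infty(f)$ preserves geometric realizations.
\end{lem}

\begin{proof}
The motives for which this holds are closed under colimits and desuspensions. We may therefore assume that $M=\UU(D)$ for a possibly nonconnective algebra $D$. With $S:=D\otimes B$ and $N:=D\otimes J$, we have
\[
  F_\infty(f)\simeq\colim_j\Omega^j\KK[S\oplus\Sigma^jN\to S].
\]

Let $\Nil(S;N)\subset\Lace(S;N)$ be the thick subcategory generated by the object $(S,0)$. The endomorphism ring of this object is $S\oplus\Omega N$, so $\Nil(S;N)\simeq\Perf(S\oplus\Omega N)$. The transition maps in \eqref{eq-DM} come from the squares
\[
\begin{array}{ccc}
\Lace(S;\Sigma^jN)&\longrightarrow&\Perf(S)\\
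\downarrow&&\downarrow\\
\Perf(S)&\longrightarrow&\Lace(S;\Sigma^{j+1}N).
\end{array}
\]
Both functors into the lower right corner land in the full subcategory $\Nil(S;\Sigma^{j+1}N)$. The sequences for $\Nil$ and $\Lace$ are therefore interleaved, and have the same colimit. It follows that $F_\infty(f)\simeq\Sigma\THH(S;N)$ naturally in $f$. By the cyclic bar construction, this preserves geometric realizations of the pair $(S,N)$.
\end{proof}

\subsection{The linear bound}

We now make Proposition~\ref{pro-const} quantitative.

\begin{prop}[Theorem~\ref{C}]\label{linear}
If $M$ is compact, there is an integer $c_0\geq1$ with the following property.
\begin{enumerate}
\item[$(\ast)$] For every $c\geq c_0$ and every $c$-connective map $f$ of connective algebras, $F[f]$ is $(c-c_0)$-connective.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c(i)\geq1$ be the least integer for which Proposition~\ref{pro-const} holds in degree $i$. It suffices to prove that
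\[
  c(i-1)\leq c(i)\leq c(i-1)+1,
\]
as we can then take $c_0:=c(0)$.

By the fundamental theorem for localizing invariants \cite{Sau}, $\Sigma\one$ is a retract of $\UU(R[t^{\pm1}])$, where $|t|=0$. Thus $\pi_{i-1}F[f]$ is a retract of $\pi_iF[f\otimes R[t^{\pm1}]]$. This gives the first inequality.

For the second, let $f\colon A\to B$ be $c$-connective with $c\geq c(i-1)+1$. We show that $\pi_iF[f]=0$ by descending induction on $c$. This holds for large $c$ by Proposition~\ref{pro-const}. So we may assume that $\pi_iF[g]=0$ whenever $g$ is $(c+1)$-connective.

First apply Lemma~\ref{excision} to the pullback of $f$ along itself. By the inductive hypothesis, the map
\[
  \pi_iF[A\times_BA\to A]\longrightarrow\pi_iF[f]
\]
is surjective. We may therefore assume that $f$ has a section.

Next apply Lemma~\ref{first-order}. The inductive hypothesis gives $\pi_iF[f_0]=0$, so $\pi_iF[f]$ injects into $\pi_i\widetilde F(B;J)$.

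Finally, apply Lemma~\ref{excision} to $B\oplus\Omega J\simeq B\times_{B\oplus J}B$. We get an exact sequence
\[
  \pi_{i-1}\widetilde F(B;\Omega J)\longrightarrow\pi_i\widetilde F(B;J)\longrightarrow\pi_{i-1}F[g],
\]
where $g$ is $2c$-connective. Both $\Omega J$ and $g$ are $c(i-1)$-connective, so the outer terms vanish.
\end{proof}

\subsection{Geometric realizations}

\begin{thm}\label{realization}
Let $M$ be compact. For every simplicial object $f_\bullet$ in $1$-connective maps of connective algebras, the assembly map is an isomorphism
\[
  \big|\KK^M[f_\bullet]\big|\iso\KK^M\big[|f_\bullet|\big].
\]
\end{thm}

\begin{proof}
Let $\Delta(f_\bullet)$ be the cofiber of the assembly map. For $c\geq1$, let $\delta(c)\in\mathbb{Z}\cup\{\pm\infty\}$ be the infimum of the connectivities of $\Delta(f_\bullet)$, taken over all levelwise $c$-connective $f_\bullet$. We have to show that $\delta(1)=\infty$. Geometric realization preserves connectivity, so $(\ast)$ gives
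\begin{equation}\label{eq-start}
  \delta(c)\geq c-c_0\qquad(c\geq c_0).
\end{equation}

Apply Construction~\ref{sequence} levelwise, and form the cofiber of the assembly map for each $F_j$. We get a sequence of spectra beginning with $\Delta(f_\bullet)$. Its colimit vanishes by Lemma~\ref{linearization}. By \eqref{eq-layers}, the fiber of its $j$-th map is $\Omega^j\Delta((f_\bullet)_j)$. Thus $\Delta(f_\bullet)$ is a sequential colimit of iterated extensions of these fibers, and
\begin{equation}\label{eq-double}
  \delta(c)\geq\inf_{j\geq0}\big(\delta(2c+2j)-j\big)\qquad(c\geq1).
\end{equation}

We claim that $\delta(c)\geq c-c_0+r$ for all $c\geq c_0$ and all $r\geq0$. The case $r=0$ is \eqref{eq-start}. If the claim holds for $r$, then \eqref{eq-double} gives
\[
  \delta(c)\geq\inf_{j\geq0}\,(2c+j-c_0+r)\geq c-c_0+r+1 .
\]
This proves the claim, so $\delta(c)=\infty$ for $c\geq c_0$. Since $2c+2j>c$, descending induction using \eqref{eq-double} extends this to all $c\geq1$.
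\end{proof}

\section{A motive orthogonal to the compact objects}

\subsection{Free algebras with periodic coefficients}

Let $k$ be a field and let $\beta$ have degree $2$. For a discrete $k$-algebra $\Lambda$, we regard $\Lambda[\beta]$ and $\Lambda[\beta^{\pm1}]$ as dg algebras with zero differential. The following computation uses the d\'evissage argument of Blumberg--Mandell \cite{BlM}.

\begin{lem}\label{periodic}
Let $\Lambda=k\langle x_1,\dotsc,x_r\rangle$ be free on generators of degree $0$, augmented by $x_i\mapsto0$. Then the spectrum
\[
  W_r:=\fib\big(\KK(\Lambda[\beta^{\pm1}])\longrightarrow\KK(k[\beta^{\pm1}])\big)
\]
is $3$-connective, and $\pi_3W_r\simeq\ker(\Lambda/[\Lambda,\Lambda]\to k)$. In particular, $\pi_3W_1\simeq xk[x]\neq0$.
\end{lem}

\begin{proof}
For a discrete $k$-algebra $\Gamma$, let $\TT_\Gamma\subset\Perf(\Gamma[\beta])$ be the thick subcategory generated by $\Gamma\simeq\Gamma[\beta]/\beta$. The quotient by it is $\Perf(\Gamma[\beta^{\pm1}])$.

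Suppose that $\Gamma$ is regular coherent. Then $\TT_\Gamma$ consists of the modules with finitely many nonzero homotopy groups, each finitely presented over $\Gamma$. Hence $\Perf(\Gamma)\to\TT_\Gamma$ is a $t$-exact functor between categories with bounded $t$-structures, and it is an equivalence on hearts. It induces an isomorphism on $\KK_i$ for $i\geq0$ by the theorem of the heart \cite{Bar}. Moreover, $\KK_{-1}$ vanishes on every category with a bounded $t$-structure \cite{AGH}.

A free algebra over a regular noetherian ring is regular coherent, and has the same K-theory as that ring \cite{Ger,Wal2}. So the previous paragraph applies to $\Gamma=\Lambda[t_1^{\pm1},\dotsc,t_m^{\pm1}]$ for every $m\geq0$. By the fundamental theorem, $\KK_{-m-1}(\TT_\Lambda)$ is a retract of $\KK_{-1}(\TT_\Gamma)=0$. We conclude that $\KK(\TT_\Lambda)\simeq\KK(\Lambda)\simeq\KK(k)$, and that $\KK(\TT_\Lambda)\to\KK(\TT_k)$ is an isomorphism.

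It follows that $W_r\simeq\KK[\Lambda[\beta]\to k[\beta]]$. Using $\KK(\Lambda)\simeq\KK(k)$ once more, $W_r$ is the fiber of the split surjection
\[
  \KK\big[\Lambda[\beta]\to\Lambda\big]\longrightarrow\KK\big[k[\beta]\to k\big].
\]
For a $c$-connective map $f\colon A\to B$ of connective rings with $c\geq1$, the spectrum $\KK[f]$ is $(c+1)$-connective, and $\pi_{c+1}\KK[f]\simeq\mathrm{HH}_0(\pi_0B;\pi_c\fib(f))$. This is \cite[Proposition~1.2]{Wal1}, see also \cite[\S3]{Lev}. The result follows by taking $c=2$.
\end{proof}

\subsection{Failure of compact generation}

\begin{const}
Let $S^2_\bullet$ be the pointed simplicial set $\Delta^2/\partial\Delta^2$, and put
\[
  T_n:=T\big(\Sigma^2R\otimes_{\mathbb{S}}\Sigma^\infty S^2_n\big).
\]
This is an augmented algebra, free on finitely many generators of degree $2$, and $T_0=T_1=R$. Since $T$ preserves colimits, $|T_\bullet|\simeq T(\Sigma^4R)$. We define
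\[
  Z_R:=\cofib\big(|\UU(T_\bullet)|\longrightarrow\UU(|T_\bullet|)\big)\quad\in\quad\Mot_R .
\]
\end{const}

\begin{thm}[Theorem~\ref{A}]\label{main}
Let $R$ be a nonzero connective $\mathbb{E}_\infty$-ring, and let $R\to k$ be a map to a field.
\begin{enumerate}
\item For every compact $M$, we have $\KK(M\otimes Z_R)=0$ and $\hom(M,Z_R)=0$.
\item We have $\pi_3\KK\big(\UU(k[\beta^{\pm1}])\otimes Z_R\big)\simeq xk[x]$. In particular, $Z_R\neq0$.
\end{enumerate}
Consequently, $\Mot_R$ is not compactly generated.
\end{thm}

\begin{proof}
A map $R\to k$ exists because $\pi_0R$ is a nonzero commutative ring. Splitting off the augmentation, we have for every motive $M$
\begin{equation}\label{eq-Z}
  \KK(M\otimes Z_R)\simeq\cofib\Big(\big|\KK^M[T_\bullet\to R]\big|\longrightarrow\KK^M[T(\Sigma^4R)\to R]\Big).
\end{equation}

If $M$ is compact, this vanishes by Theorem~\ref{realization}. By Theorem~\ref{efimov}(1), $M$ is dualizable and $M^\vee$ is compact. Hence $\hom(M,Z_R)\simeq\KK(M^\vee\otimes Z_R)=0$ as well.

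Now take $M=\UU(k[\beta^{\pm1}])$. Multiplying the generators by powers of $\beta$ identifies a free $k[\beta^{\pm1}]$-algebra on $r$ generators of even degrees with $k\langle x_1,\dotsc,x_r\rangle[\beta^{\pm1}]$. So the target in \eqref{eq-Z} is $W_1$, and each term of the simplicial spectrum in the source is some $W_r$. These terms are $3$-connective by Lemma~\ref{periodic}, and they vanish in simplicial degrees $0$ and $1$. The skeletal filtration then shows that the source is $5$-connective. Therefore $\pi_3$ of the cofiber is $\pi_3W_1\simeq xk[x]$.
\end{proof}

Connectivity of the base matters only through the existence of a point with values in a field.

\begin{cor}\label{general-base}
Let $\EE$ be a rigidly compactly generated symmetric monoidal stable category. Assume that there is a symmetric monoidal colimit preserving functor $\EE\to\Mod_k$ for some field $k$. Then the category $\Mot_\EE$ of $\EE$-linear localizing motives is not compactly generated.
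\end{cor}

\begin{proof}
Suppose that it is. The category $\Mot_\EE$ is rigid by \cite{EfRig}, so it is generated by dualizable objects. Base change $\Mot_\EE\to\Mot_k$ preserves colimits and dualizable objects. By Theorem~\ref{main}(1), the functor $\KK(-\otimes Z_k)$ then vanishes on its image.

Let $\mathbb{S}[\beta]$ be the free $\mathbb{E}_1$-ring on a class of degree $2$. Then $\Perf(k[\beta^{\pm1}])$ is the base change to $k$ of the quotient of $\Perf(\mathbb{S}[\beta])$ by the cofiber of $\beta$. So $\UU(k[\beta^{\pm1}])$ lies in the image, contradicting Theorem~\ref{main}(2).
\end{proof}

\subsection{Compactifications and resolutions}

In this subsection $R=k$ is a field. A category is \emph{finitely presented} if it is compact in $\Cat_k$. It is \emph{proper} if it is generated by one object and has perfect mapping complexes. We use the following facts from \cite{TV}.
\begin{enumerate}
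\item Every category is a filtered colimit of finitely presented ones.
\item Finitely presented categories have the form $\Perf(A)$ and are smooth, meaning that the diagonal bimodule is perfect.
\item If $\cS$ is smooth, then $\cS^\vee$ has perfect mapping complexes.
\end{enumerate}
Smooth and proper categories are dualizable in $\Cat_k$, so their motives are compact.

\begin{thm}[Theorem~\ref{B}]\label{no-res}
Let $k$ be any field.
\begin{enumerate}
\item Some finitely presented $k$-linear category is not a Verdier quotient of a smooth and proper category.
\item Some proper $k$-linear category admits no fully faithful functor to a smooth and proper category.
\end{enumerate}
\end{thm}

\begin{proof}
Assuming that one of the assertions fails, we show that every composite of three trace-class functors factors through a smooth and proper category. Every basic nuclear category is then a sequential colimit of smooth and proper ones. By Theorem~\ref{efimov}(2), this makes $\Mot_k$ compactly generated, contradicting Theorem~\ref{main}.

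We begin with a general remark. Let $\CC\to\DD$ be trace-class. Write $\CC^\vee$ and $\DD$ as filtered colimits of finitely presented categories. The object of $\CC^\vee\otimes\DD$ inducing the functor comes from some $P\in\cS\otimes\TT$ with $\cS$ and $\TT$ finitely presented. So the functor factors as
\begin{equation}\label{eq-factor}
  \CC\longrightarrow\cS^\vee\xrightarrow{\ P\ }\TT\longrightarrow\DD .
\end{equation}

\emph{Suppose that (1) fails.} Write $\cS=\Perf(A)$ and $\TT=\Perf(B^{\mathrm{op}})$, so that $P$ is a perfect $A$-$B$-bimodule. Consider the triangular algebra
\[
  G:=\begin{pmatrix}A&P\\0&B\end{pmatrix}.
\]
It is the tensor algebra over $A\times B$ on a compact bimodule, so $\Perf(G)$ is finitely presented. By assumption, $\Perf(G)$ is a quotient of a smooth and proper category $\overline\GG$. Extension along a quotient functor sends the diagonal bimodule to the diagonal bimodule. Hence the composite
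\[
  \overline\GG\otimes\overline\GG{}^{\mathrm{op}}\longrightarrow\Perf(G)\otimes\Perf(G^{\mathrm{op}})\longrightarrow\cS\otimes\TT,
\]
whose second map is induced by the projections $G\to A$ and $G\to B$, sends the diagonal to $A\otimes_GB$.

As a right $G$-module, $A$ is the cofiber of $P\otimes_Be_2G\to e_1G$, where $e_1,e_2$ are the diagonal idempotents. Thus $A\otimes_GB\simeq\Sigma P$. In particular, $P$ lifts to $\cS\otimes\overline\GG{}^{\mathrm{op}}$, and the middle functor in \eqref{eq-factor} factors through $\overline\GG{}^{\mathrm{op}}$.

\emph{Suppose that (2) fails.} Let $\CC_0\to\CC_1\to\CC_2\to\CC_3$ be trace-class functors. Applying \eqref{eq-factor} to the first two, we factor their composite with the third as
\[
  \CC_0\longrightarrow\TT_0\longrightarrow\cS^\vee\longrightarrow\TT\longrightarrow\CC_3,
\]
where $\TT_0$, $\cS$ and $\TT$ are finitely presented and the last functor is trace-class. The thick subcategory $\cA\subset\cS^\vee$ generated by the image of $\TT_0$ is proper. The last functor is induced by an object $Q\in\cA'\otimes\CC_3$, where $\cA'\subset\TT^\vee$ is a thick subcategory generated by one object. This $\cA'$ is proper as well.

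Evaluation gives a pairing $\varepsilon\colon\cA'\otimes\cA\to\Perf(k)$, and the functor $\cA\to\CC_3$ is obtained by contracting $\varepsilon$ with $Q$. Glue $\cA'^{\mathrm{op}}$ and $\cA$ semi-orthogonally, so that $\hom(a',a)=\varepsilon(a',a)$. The result is proper, so by assumption it embeds in a smooth and proper category $\overline\cA$. The formula $\hom_{\overline\cA}(a',-)$ extends $\varepsilon$ to a pairing $\cA'\otimes\overline\cA\to\Perf(k)$. Contracting this with $Q$ extends $\cA\to\CC_3$ to $\overline\cA$. Hence $\CC_0\to\CC_3$ factors through $\overline\cA$.
\end{proof}

\begin{thebibliography}{BGT14}

\bibitem[AGH19]{AGH} B.~Antieau, D.~Gepner and J.~Heller, \emph{K-theoretic obstructions to bounded t-structures}, Invent. Math. 216 (2019).

\bibitem[Bar15]{Bar} C.~Barwick, \emph{On exact $\infty$-categories and the theorem of the heart}, Compos. Math. 151 (2015).

\bibitem[Ben26]{BM} S.~Ben-Moshe, \emph{Algebraic K-theory of quotient ring spectra}, arXiv:2609.01843.

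\bibitem[BGT13]{BGT1} A.~Blumberg, D.~Gepner and G.~Tabuada, \emph{A universal characterization of higher algebraic K-theory}, Geom. Topol. 17 (2013).

\bibitem[BGT14]{BGT2} A.~Blumberg, D.~Gepner and G.~Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. 260 (2014).

\bibitem[BM08]{BlM} A.~Blumberg and M.~Mandell, \emph{The localization sequence for the algebraic K-theory of topological K-theory}, Acta Math. 200 (2008).

\bibitem[Car95]{Car} G.~Carlsson, \emph{On the algebraic K-theory of infinite product categories}, K-Theory 9 (1995).

\bibitem[CF23]{CF} A.~C\'ordova Fedeli, \emph{Topological Hochschild homology of adic rings}, PhD thesis, University of Copenhagen, 2023.

\bibitem[DM94]{DM} B.~Dundas and R.~McCarthy, \emph{Stable K-theory and topological Hochschild homology}, Ann. of Math. 140 (1994).

\bibitem[Efi20]{EfComp} A.~Efimov, \emph{Categorical smooth compactifications and generalized Hodge-to-de Rham degeneration}, Invent. Math. 222 (2020).

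\bibitem[Efi25a]{EfLim} A.~Efimov, \emph{Localizing invariants of inverse limits}, arXiv:2502.04123.

\bibitem[Efi25b]{EfRig} A.~Efimov, \emph{Rigidity of the category of localizing motives}, arXiv:2510.17010.

\bibitem[Ger74]{Ger} S.~Gersten, \emph{K-theory of free rings}, Comm. Algebra 1 (1974).

\bibitem[HNS24]{HNS} Y.~Harpaz, T.~Nikolaus and V.~Saunier, \emph{Trace methods for stable categories I: The linear approximation of algebraic K-theory}, arXiv:2411.04743.

\bibitem[HSS17]{HSS} M.~Hoyois, S.~Scherotzke and N.~Sibilla, \emph{Higher traces, noncommutative motives, and the categorified Chern character}, Adv. Math. 309 (2017).

\bibitem[Kal17]{Kal} D.~Kaledin, \emph{Spectral sequences for cyclic homology}, in: Algebra, Geometry, and Physics in the 21st Century, Progr. Math. 324, 2017.

\bibitem[KL15]{KL} A.~Kuznetsov and V.~Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015).

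\bibitem[KW19]{KW} D.~Kasprowski and C.~Winges, \emph{Algebraic K-theory of stable $\infty$-categories via binary complexes}, J. Topol. 12 (2019).

\bibitem[Lev22]{Lev} I.~Levy, \emph{The algebraic K-theory of the K(1)-local sphere via TC}, arXiv:2209.05314.

\bibitem[LS25]{LS} I.~Levy and V.~Sosnilo, \emph{$c$-structures and trace methods beyond connective rings}, arXiv:2509.14774.

\bibitem[LT19]{LT} M.~Land and G.~Tamme, \emph{On the K-theory of pullbacks}, Ann. of Math. 190 (2019).

\bibitem[Lur17]{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem[McC97]{McC} R.~McCarthy, \emph{Relative algebraic K-theory and topological cyclic homology}, Acta Math. 179 (1997).

\bibitem[MW24]{MW} S.~Meyer and F.~Wagner, \emph{$q$-Hodge complexes and refined $\mathrm{TC}^-$}, arXiv:2410.23115.

\bibitem[Ras18]{Ras} S.~Raskin, \emph{On the Dundas--Goodwillie--McCarthy theorem}, arXiv:1807.06709.

\bibitem[Sau23]{Sau} V.~Saunier, \emph{The fundamental theorem of localizing invariants}, Ann. K-Theory 8 (2023).

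\bibitem[TV07]{TV} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[Wal78a]{Wal1} F.~Waldhausen, \emph{Algebraic K-theory of topological spaces I}, Proc. Sympos. Pure Math. 32 (1978).

\bibitem[Wal78b]{Wal2} F.~Waldhausen, \emph{Algebraic K-theory of generalized free products}, Ann. of Math. 108 (1978).

\end{thebibliography}

\end{document}
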